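\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{prop}{Proposition}[section]
\newtheorem{teo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{nada}[prop]{}
\newtheorem{defi}[prop]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Vv}{\mathcal{V}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}

\title{Spherical classes of projective varieties need not form a Hodge structure}
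\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If a smooth complex projective variety $X$ is simply connected, then by Morgan's theory the classes of spheres
span a Hodge substructure of $H_n(X;\QQ)$. Katzarkov, Pantev and To\"en extended this fact to a class of
non-simply connected varieties. We prove that it is false in general, in every degree $n\geq 2$.
The examples are abelian branched coverings of compact ball quotients, whose intersection form is degenerate
on the spherical classes. As an application, we obtain a projective surface $X$ such that $H^2(\pi_1(X);\QQ)$
is not a Hodge substructure of $H^2(X;\QQ)$. Thus the cohomology of a K\"ahler group need not carry a mixed
Hodge structure compatible with that of the manifold.
\end{abstract}
\maketitle

\section{Introduction}
Morgan \cite{Mo}, following the work of Deligne, Griffiths, Morgan and Sullivan \cite{DGMS}, endowed the rational
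homotopy groups of a simply connected smooth complex variety $X$ with mixed Hodge structures, for which the
Hurewicz map is a morphism (see also Hain \cite{Ha}). In particular the space of \textit{spherical classes}
$$\Pi_n(X):=\mathrm{Im}\left(\pi_n(X)\otimes\QQ\lra H_n(X;\QQ)\right),\qquad n\geq 2,$$
is a Hodge substructure of $H_n(X;\QQ)$. This last assertion makes sense for every smooth projective variety, and
the problem is to decide whether it always holds. It was studied by Katzarkov, Pantev and To\"en \cite{KPT} by means
of a Hodge decomposition on the schematic homotopy type. They gave a positive answer under additional hypotheses.
The main one is that $\pi_1(X)$ be algebraically good: its cohomology with finite-dimensional coefficients
must agree with that of its pro-algebraic completion.
\\

For $n=2$ this is a problem about K\"ahler groups. By Hopf's theorem, $H^2(\pi_1(X);\QQ)$ is the annihilator of
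$\Pi_2(X)$ in $H^2(X;\QQ)$, so one is asking whether the second cohomology of the fundamental group inherits
a Hodge structure from $X$. The part that comes from the Malcev completion does, since by \cite{DGMS} it is
spanned by products of classes of degree one. To our knowledge, the general case has remained open in
every degree $n\geq 2$.
\\

We show that the answer is negative in all these degrees. For each $n\geq 2$ we construct a smooth projective
variety $X$ of dimension $n$ such that $\Pi_n(X)$ consists of primitive classes and the intersection form is
degenerate on $\Pi_n(X)$. By the Hodge-Riemann relations, $\Pi_n(X)$ is not a Hodge substructure.
For $n=2$ the failure is forced by the homotopy type: it occurs on every compact K\"ahler surface
homotopy equivalent to $X$.
\\

Our varieties are coverings of ball quotients branched along totally geodesic divisors. Such coverings were
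used by Zheng \cite{Zh} and by Stover and Toledo \cite{ST} to obtain negatively curved, hence aspherical,
manifolds, and we rely on the existence theorem of \cite{ST}. Here the branch divisors are made to cross, so that
they bound real simplices lying far apart from each other. Over each simplex there are spheres, namely the
cycles of Pham \cite{Ph}. For a suitable character of the covering group we show that the simplices account for all
the middle homology over the ball, and that this homology is isotropic. A square integrable holomorphic form and
L\"uck's approximation theorem \cite{Lu} then show that the spheres survive in a compact quotient.
Two further ideas are borrowed. Congruence conditions are used to control intersections of geodesic cycles, as in
Millson and Raghunathan \cite{MR}, and twisted homology is bounded by reduction modulo a prime, as in
Papadima and Suciu \cite{PS}.
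\\

The plan is the following. Section 2 contains the local study of the branched coverings.
In Section 3 we construct an arrangement of hyperplanes in the ball and prove the isotropy statement
(Theorem \ref{isotropy}). In Section 4 we pass to compact quotients and obtain the main result
(Theorem \ref{main}). Section 5 draws the consequences for the cohomology of K\"ahler groups.

\section{Homology of Kummer Coverings}
We consider coverings obtained by extracting cube roots of $n+1$ functions, and single out a summand of their
middle homology. When the branch locus is a hyperplane arrangement in a convex set, this summand
is controlled by the vertices of the arrangement.
\\

An integer $n\geq 2$ is fixed throughout. Homology has rational coefficients unless others are indicated.
We write $u\cdot v$ for the intersection number of two classes of degree $n$ in a complex manifold of dimension $n$,
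compact or not. It is preserved by open embeddings. If $q$ is an unramified Galois covering with group $K$, then
\begin{equation}\label{projection}
q_*u\cdot q_*v=\sum_{k\in K}u\cdot kv.
\end{equation}

\subsection*{Kummer coverings}
Let $\zeta=e^{2\pi\sqrt{-1}/3}$ and $G=\mu_3^{n+1}$. For $0\leq i\leq n$, let $t_i\in G$ have entry $\zeta$ in position
$i$ and $1$ elsewhere. Choose integers
$$a_0,\dots,a_n\in\{1,2\}\quad\text{with}\quad a_0+\dots+a_n=3b,\quad b\in\ZZ.$$
This is possible because the sum takes all values from $n+1$ to $2n+2$. Define a character of $G$ by $\chi(t_i)=\zeta^{a_i}$, and let
$$\eps:=\frac{1}{|G|}\sum_{t\in G}\left(\chi(t)+\chi(t)^{-1}\right)t\in\QQ[G].$$
This is an idempotent, and $\chi$ identifies $\eps\QQ[G]$ with $\QQ(\zeta)$. Since $\eps$ is invariant under $t\mapsto t^{-1}$,
it is self-adjoint for every $G$-invariant bilinear form.

\begin{defi}
Let $s_0,\dots,s_n$ be holomorphic functions on an open set $W\subset\CC^n$. Assume that at each point, the differentials
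of those $s_i$ which vanish there are linearly independent. The associated \textit{Kummer covering} is the complex manifold
$$Z_W:=\{(z,w)\in W\times\CC^{n+1}\,;\,w_i^3=s_i(z)\text{ for all }i\},$$
with $G$ acting on $w$. We let $M_W:=W\setminus\{s_0\cdots s_n=0\}$ and denote by $Z_W^\circ$ its preimage in $Z_W$.
\end{defi}

\begin{nada}\label{forms}
Let $y=\prod w_i^{a_i}$ and $dz=dz_1\wedge\dots\wedge dz_n$. For a holomorphic function $f$ on $W$ put
$$\omega_f:=f\,dz/y.$$
This form is holomorphic on $Z_W$. Indeed, the $s_i$ vanishing at a given point are part of a coordinate system,
$ds_i=3w_i^2dw_i$ and $a_i\leq 2$. We have $t^*\omega_f=\chi(t)^{-1}\omega_f$. Hence $\omega_f$ has the
same period on $u$ and on $\eps u$, for all $u\in H_n(Z_W)$.
\end{nada}

Let $\lambda=1-\zeta$ and let $\Lambda$ be the localization of $\ZZ[\zeta]$ at the prime $(\lambda)$. It is a discrete
valuation ring with residue field $\FF_3$, and $3\Lambda=\lambda^2\Lambda$. The unramified covering $Z^\circ_W\to M_W$
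and the character $\chi$ define a local system $\Ll$ of free $\Lambda$-modules of rank one on $M_W$. We write
$$T(W):=H_n(M_W;\Ll)=H_n\left(C_*(Z_W^\circ;\ZZ)\otimes_{\ZZ[G]}\Lambda\right).$$

\begin{lem}\label{comparison}
There are isomorphisms $T(W)\otimes\QQ\cong\eps H_n(Z_W^\circ)\cong\eps H_n(Z_W)$, compatible with inclusions of open sets.
The second one is induced by $Z^\circ_W\subset Z_W$.
\end{lem}
\begin{proof}
The first follows from $\Lambda\otimes\QQ\cong\eps\QQ[G]$. For the second, duality gives
$$H_k(Z_W,Z_W^\circ)\cong H_c^{2n-k}(Z_W\setminus Z_W^\circ).$$
Stratify $Z_W\setminus Z_W^\circ$ by the set of indices $i$ with $w_i=0$. On each stratum some $t_i$ acts trivially.
As $\chi(t_i)\neq 1$, the idempotent $\eps$ kills the compactly supported cohomology of each stratum, hence that of their union.
\end{proof}

\subsection*{Hyperplanes in a convex set}
\begin{defi}
Consider an arrangement of affine hyperplanes which is locally finite and has normal crossings in a convex open set
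$W\subset\CC^n$. A \textit{vertex} is a point of $W$ lying on $n$ of the hyperplanes. A \textit{line} is a non-empty
intersection of $W$ with $n-1$ of them. A finite set of vertices is \textit{balanced} if no line contains exactly one of its points.
\end{defi}

In this subsection $W$ is convex and semialgebraic, and $\{s_0\cdots s_n=0\}$ is the trace on $W$ of a finite set
$\Aa$ of affine hyperplanes. Then $M_W$ has the homotopy type of a finite complex, so $T(W)$ is a finitely generated
$\Lambda$-module. For $H\in\Aa$ let $e_H\in H^1(M_W;\FF_3)$ be the winding number around $H$. Order $\Aa$, and for
$S\subset\Aa$ put $e_S=\prod_{H\in S}e_H$ and $W_S=W\cap\bigcap_{H\in S}H$.
The following is a variant of Brieskorn's computation \cite{Br}.

\begin{lem}\label{brieskorn}
The classes $e_S$ with $|S|=k$ and $W_S\neq\emptyset$ form a basis of $H^k(M_W;\FF_3)$. If $W_S=\emptyset$ then $e_S=0$.
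\end{lem}
\begin{proof}
Let $j:M_W\to W$ be the inclusion. The section of $R^kj_*\FF_3$ defined by $e_S$ vanishes outside $W_S$. Since crossings
are normal, these sections identify $R^kj_*\FF_3$ with the direct sum of the constant sheaves on the sets $W_S$ with $|S|=k$.
These sets are convex, so the sheaves have no higher cohomology. The Leray spectral sequence gives
$H^k(M_W;\FF_3)=H^0(W,R^kj_*\FF_3)$, and both claims follow.
\end{proof}

For a vertex $p$ write $e_p=e_S$, where $S$ is the set of hyperplanes through $p$. Given $u\in T(W)$,
let $\bar u\in H_n(M_W;\FF_3)$ be its reduction modulo $\lambda$, and define
$$\supp u:=\{\text{vertices }p\in W\,;\,\langle e_p,\bar u\rangle\neq 0\}.$$

\begin{lem}[cf. \cite{PS}]\label{support}
Let $u\in T(W)$. Then:
\begin{enumerate}[(1)]
\item The set $\supp u$ is empty if and only if $u\in\lambda T(W)$.
\item The set $\supp u$ is balanced.
\item If $u$ is the image of $u'\in T(W')$, with $W'\subset W$ open, convex and semialgebraic, then $\supp u=\supp u'$.
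\end{enumerate}
\end{lem}
\begin{proof}
By Lemma \ref{brieskorn} the support is empty exactly when $\bar u=0$. Hence (1) follows from the homology sequence of
$0\to\Ll\xrightarrow{\lambda}\Ll\to\FF_3\to 0$. The same lemma shows that $e_p$ vanishes on $M_{W'}$ when
$p\notin W'$, which gives (3).

We prove (2). If $H$ meets $W$, then $H\cap W$ lies in the zero set of exactly one $s_i$, and we put $a_H=a_i$.
Let $\alpha=\sum a_He_H$, the sum being over these hyperplanes. The meridians generate $H_1(M_W;\ZZ)$, so the monodromy
of $\Ll$ is $\zeta^{\pm\alpha}\equiv 1\mp\alpha\lambda$ modulo $\lambda^2$. Thus
$$0\lra\lambda\Ll/\lambda^2\Ll\lra\Ll/\lambda^2\Ll\lra\Ll/\lambda\Ll\lra 0$$
is an extension of constant local systems of $\FF_3$-vector spaces, whose connecting map is the cap product with
$\pm\alpha$. As $\bar u$ lifts to $\Ll$, we get $\alpha\cap\bar u=0$. For a line $W_S$, with $|S|=n-1$, it follows that
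$$0=\langle e_S\,\alpha,\bar u\rangle=\sum_{H\notin S}\pm a_H\langle e_{S\cup\{H\}},\bar u\rangle.$$
Since $a_H\neq 0$ in $\FF_3$, the non-zero terms of this sum correspond bijectively to the points of $\supp u$ on the line.
There cannot be exactly one of them.
\end{proof}

\subsection*{The standard simplex}
Let $\ell_0=1-z_1-\dots-z_n$ and $\ell_j=z_j$ for $1\leq j\leq n$. Put
$$H_i:=\{\ell_i=0\}\subset\CC^n,\qquad\Delta:=\{z\in\RR^n\,;\,\ell_i(z)\geq 0\text{ for all }i\}.$$
The sphere in the next lemma is the cycle of Pham \cite{Ph}.

\begin{lem}\label{local}
Let $W$ be a convex open set containing $\Delta$. Assume that $s_i/\ell_i$ is holomorphic and nowhere zero on $W$ for each $i$,
and let $c_i$ be a holomorphic cube root of it. Then:
\begin{enumerate}[(1)]
\item There is a class $\sigma\in H_n(Z_W)$, represented by a map $S^n\to Z_W$, such that for all holomorphic $f$,
$$\int_\sigma\omega_f=\prod_i(1-\zeta^{-a_i})\int_\Delta f\prod_i c_i^{-a_i}\,\ell_i^{-a_i/3}\,dz.$$
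\item The module $T(W)$ is non-zero.
\item The intersection form vanishes on $\eps H_n(Z_W)$.
\end{enumerate}
\end{lem}
\begin{proof}
In the coordinates $w_i/c_i$, the manifold $Z_W$ is an open subset of the affine Fermat cubic.
The points where all these coordinates are real and non-negative form a smooth simplex $\wt\Delta$, which projects
homeomorphically onto $\Delta$. Its $i$-th face is fixed by $t_i$. Therefore the $2^{n+1}$ simplices of the chain
$\prod_i(1-t_i)\wt\Delta$ are glued as the facets of a cross-polytope, and this chain is the fundamental cycle of a sphere.
Let $\sigma$ be its class. The formula in (1) follows from $t_i^*\omega_f=\zeta^{-a_i}\omega_f$.
For $f=\prod c_i^{a_i}$ the period is non-zero. Hence $\eps\sigma\neq 0$ by \ref{forms}, and (2) follows from Lemma \ref{comparison}.

To prove (3) we may assume that $s_i=\ell_i$, and replace $Z_W$ by $Z_W^\circ$. Let $K=\ker\chi$ and let
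$q:Z_W^\circ\to Z_W^\circ/K$ be the quotient. Its target is the covering $y^3=\prod\ell_i^{a_i}$ of $M_W$.
Since $\sum a_i=3b$, the functions $\xi_j=\ell_j/\ell_0$ and $\eta=y/\ell_0^b$ embed it as an open subset of
$$P:=\{(\xi,\eta)\in(\CC^*)^n\times\CC^*\,;\,\eta^3=\xi_1^{a_1}\cdots\xi_n^{a_n}\}.$$
This is a connected Lie group, because $a_1$ is prime to $3$. The embedding is equivariant if $G$ multiplies $\eta$
by $\chi$. This action is by translations, so it is trivial on homology and $\eps H_n(P)=0$.
Now let $u,v\in\eps H_n(Z^\circ_W)$. Then $q_*u$ vanishes in $H_n(P)$, so $q_*u\cdot q_*v=0$.
As $v$ is $K$-invariant, (\ref{projection}) gives $|K|\,u\cdot v=0$.
\end{proof}

\section{Sparse Arrangements in the Ball}
We translate the hyperplanes $H_i$ by a deep congruence subgroup of a cocompact lattice.
Within any large fixed distance, the resulting arrangement is a copy of part of the original one. Negative
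curvature then allows us to deduce a global statement from Lemma \ref{local}.

\subsection*{An arithmetic arrangement}
Let $E=\QQ(\sqrt2,\sqrt{-1})\subset\CC$, with ring of integers $\Oo_E$. Consider the hermitian form
$$\langle x,x'\rangle=-\sqrt2\,x_0\bar x'_0+x_1\bar x'_1+\dots+x_n\bar x'_n$$
on $\CC^{n+1}$ and denote its unitary group by $U(n,1)$. In the coordinates $z_j=x_j/x_0$, the negative lines form the ball
$\BB=\{z\in\CC^n\,;\,|z|^2<\sqrt2\}$. The automorphism $\tau$ of $E$ which fixes $\sqrt{-1}$ and
changes the sign of $\sqrt2$ takes the form to a positive definite one. In particular the form is anisotropic over $E$.
For $N\geq 3$, the group
$$\Gamma(N):=\{\gamma\in U(n,1)\cap GL_{n+1}(\Oo_E)\,;\,\gamma\equiv 1\bmod N\}$$
is torsion-free and acts on $\BB$ freely, properly discontinuously and with projective quotient. These groups are
standard examples of cocompact congruence arithmetic lattices \textit{of simple type} (see \cite{ST}).
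\\

Let $d$ be the complex hyperbolic distance on $\BB$, and $B(p,R)$ the closed ball of center $p$ and radius $R$.
A vector $u$ with $\langle u,u\rangle>0$ defines a hyperplane $u^\perp$ of $\BB$. Let
$v_0=(1,\sqrt2,\dots,\sqrt2)$, and let $v_1,\dots,v_n$ be the last $n$ vectors of the standard basis.
The $v_i$ form a basis of $\CC^{n+1}$, and $v_i^\perp=H_i\cap\BB$. Note that $\Delta\subset\BB$.
Put $\Vv_i:=\Gamma(N)v_i$.

\begin{lem}\label{sparse}
Let $R>0$. If $N$ is large enough, the following holds. For every $p\in\BB$ there exist $g\in U(n,1)$ and
$I\subset\{0,\dots,n\}$ such that the pairs $(i,u)$ with $u\in\Vv_i$ and $u^\perp\cap B(p,R)\neq\emptyset$
are exactly the pairs $(i,gv_i)$ with $i\in I$.
\end{lem}
\begin{proof}
Let $(i,u)$ and $(j,u')$ be two such pairs. Then
$$x:=\langle u,u'\rangle-\langle v_i,v_j\rangle\in N\Oo_E.$$
The Cauchy-Schwarz inequality for the conjugate form bounds $|\tau(x)|$ in terms of $v_i$ and $v_j$ alone.
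The orthogonal complement of a negative line is positive definite, so the vectors of a given positive norm whose
hyperplane meets $B(0,R)$ form a compact set. As $U(n,1)$ is transitive on $\BB$, this bounds $|x|$ independently of
$p$ and $N$. Since $(\mathrm{id},\tau)$ embeds $\Oo_E$ as a lattice in $\CC^2$, we get $x=0$ for $N$ large.

If $i=j$, it follows that $\langle u-u',u-u'\rangle=0$, so $u=u'$. Hence the pairs form a family $(i,u_i)_{i\in I}$
with the same Gram matrix as $(v_i)_{i\in I}$. This matrix is non-degenerate: either the $v_i$, $i\in I$, are a basis, or they
are independent and orthogonal to the negative line given by a vertex of $\Delta$. Witt's theorem provides $g$.
\end{proof}

\begin{nada}\label{constants}
We now choose $R$ and $N$. Let $(x|x')_p=\frac12\left(d(p,x)+d(p,x')-d(x,x')\right)$.
The space $\BB$ is Gromov hyperbolic, with boundary the sphere $\partial\BB$ (see Chapters II.10 and III.H of \cite{BH}).
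Thus there is $\delta\geq 0$ such that for all points $p,o,x,x'$,
\begin{equation}\label{gromov}
(x|x')_p\geq\min\{(x|o)_p,(x'|o)_p\}-\delta.
\end{equation}
Call \textit{standard line} the intersection with $\BB$ of the complex line through two vertices of $\Delta$.
Two distinct such complex lines can meet only at a vertex, so they have no common point in $\partial\BB$.
Hence there is a constant $\kappa$ such that $(x|x')_p\leq\kappa$ whenever $p$ is a vertex of $\Delta$ and $x,x'$
lie on distinct standard lines. Otherwise two such lines would contain sequences with the same limit in $\partial\BB$.

Let $V=\{|z|^2<6/5\}$. It contains $\Delta$ and is relatively compact in $\BB$. Fix
$$R\geq\max\{2(\kappa+\delta),\,\mathrm{diam}_d\,V\},$$
and fix $N\geq3$ as in Lemma \ref{sparse}.
\end{nada}

Let $D_i=\bigcup_{u\in\Vv_i}u^\perp$. By Lemma \ref{sparse} the $D_i$ are smooth closed hypersurfaces of $\BB$ without common
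components, and their union is a locally finite arrangement with normal crossings. From now on, vertices and lines refer
to this arrangement. Its \textit{simplices} are the sets $g\Delta$ with $g$ in
$$\Ss:=\{g\in U(n,1)\,;\,gv_i\in\Vv_i\text{ for all }i\}.$$
Note that $1\in\Ss$.

\begin{lem}\label{disjoint}
For $g\in\Ss$ we have $D_i\cap gV=g(H_i\cap V)$. The sets $gV$, with $g\in\Ss$, are pairwise disjoint.
\end{lem}
\begin{proof}
If $p\in gV$ then $gV\subset B(p,R)$, and $(gv_i)^\perp$ meets $gV$. By Lemma \ref{sparse}, $gv_i$ is the only element
of $\Vv_i$ whose hyperplane meets $B(p,R)$. This proves the first claim. It also shows that $p$ determines all the $gv_i$, hence $g$.
\end{proof}

\subsection*{Balanced sets and isotropy}
\begin{prop}\label{balanced}
Every non-empty balanced set $A$ contains the $n+1$ vertices of some simplex.
\end{prop}
\begin{proof}
Fix $o\in\BB$ and let $p\in A$ be at maximal distance from $o$. Let $g$ and $I$ be given by Lemma \ref{sparse} at $p$.
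Every vertex in $B(p,R)$ lies on $n$ of the hyperplanes $(gv_i)^\perp$ with $i\in I$, so it is a vertex of $g\Delta$.
Let $A_0=A\cap B(p,R)$ and $k=|A_0|\geq 1$. If $k=n+1$, then $I=\{0,\dots,n\}$, so $g\in\Ss$ and we are done.

Suppose that $k\leq n$. Among the images under $g$ of the standard lines, $k(n+1-k)\geq 2$ join a point of $A_0$
to a vertex of $g\Delta$ outside $A_0$. Each of them is a line of the arrangement, being cut out by $n-1$ of the
hyperplanes through a point of $A_0$. Each contains exactly one point of $A_0$, and therefore, $A$ being balanced,
a point of $A\setminus B(p,R)$. Choose such points $x$ and $x'$ on two of these lines. From $d(o,x)\leq d(o,p)$ we get
$$(x|o)_p\geq\tfrac12d(p,x)>\tfrac12R,$$
and likewise for $x'$. By (\ref{gromov}), $(x|x')_p>R/2-\delta\geq\kappa$. Since $g$ is an isometry, this contradicts the choice of $\kappa$.
\end{proof}

\begin{teo}\label{isotropy}
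Let $s_0,\dots,s_n$ be holomorphic functions on $\BB$ with divisors $D_0,\dots,D_n$. Then
$u\cdot v=0$ for all $u\in\eps H_n(Z_\BB)$ and all $v\in H_n(Z_\BB)$.
\end{teo}
\begin{proof}
Since $\eps$ is self-adjoint we may assume that $v\in\eps H_n(Z_\BB)$. Cycles are compact, so it suffices to show that the
intersection form vanishes on $\eps H_n(Z_U)$ for every open ball $U$ centered at $0$ and relatively compact in $\BB$.

Let $\Ss_U$ be the finite set of those $g\in\Ss$ for which all vertices of $g\Delta$ lie in $U$. For $g\in\Ss_U$ put
$W_g=U\cap gV$. The images of $U$ and $V$ under $U(n,1)$ are ellipsoids. Hence $W_g$ and $g^{-1}W_g$ are convex and
semialgebraic, and the latter contains $\Delta$, since it contains its vertices. By Lemma \ref{disjoint},
Lemma \ref{local} applies to the functions $s_i\circ g$ on $g^{-1}W_g$. Thus $T(W_g)\neq 0$, and the intersection
form vanishes on $\eps H_n(Z_{W_g})$.

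As $T(W_g)$ is finitely generated and non-zero, it has an element not divisible by $\lambda$. Let $u_g\in T(U)$ be the image
of such an element. By Lemma \ref{support}, $\supp u_g$ is a non-empty balanced subset of $gV$. By Proposition
\ref{balanced} and Lemma \ref{disjoint} it is the set of vertices of $g\Delta$. These sets are pairwise disjoint.

Given an element of $T(U)$, we can therefore subtract from it a linear combination of the $u_g$ so that the support of the
difference misses a vertex of $g\Delta$ for each $g\in\Ss_U$. This support is balanced and lies in $U$, so it is empty by
Proposition \ref{balanced}. By Lemma \ref{support}.(1),
$$T(U)=\sum_{g\in\Ss_U}\Lambda u_g+\lambda T(U).$$
By Nakayama's lemma the $u_g$ generate $T(U)$. Hence, by Lemma \ref{comparison}, $\eps H_n(Z_U)$ is the sum of the images
of the spaces $\eps H_n(Z_{W_g})$. Each image is isotropic, and two distinct ones are orthogonal because the $W_g$ are disjoint.
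\end{proof}

\section{Spherical Classes of Projective Varieties}
We realize $Z_\BB$ as a covering space of a tower of projective varieties, and show that the class $\eps\sigma$
of Lemma \ref{local} is non-zero far enough up the tower.

\subsection*{Branched coverings of ball quotients}
The following result is the basis of the construction of cyclic branched coverings by Stover and Toledo.
It rests on the work of Bergeron, Millson and Moeglin \cite{BMM}, which is used to write the class of the divisor,
on a finite covering, as a rational combination of products of classes of degree one.

\begin{teo}[\cite{ST}]\label{stovertoledo}
Let $Y$ be the quotient of the ball of dimension $n\geq 2$ by a torsion-free cocompact congruence arithmetic lattice
of simple type. Let $C\subset Y$ be a smooth totally geodesic divisor and let $k\geq 2$. Then there is a finite unramified
covering $Y'\to Y$ such that the pull-back of $[C]$ is divisible by $k$ in $H^2(Y';\ZZ)$.
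\end{teo}

\begin{nada}\label{tower}
Each $D_i$ descends to a smooth totally geodesic divisor of $\Gamma(N)\backslash\BB$. Applying Theorem \ref{stovertoledo}
to each of them, we find a subgroup $\Gamma\subset\Gamma(N)$ of finite index such that the classes of the divisors
$C_i=\Gamma\backslash D_i$ of $Y=\Gamma\backslash\BB$ are all divisible by $3$. By the Lefschetz theorem on
$(1,1)$-classes and the divisibility of $\mathrm{Pic}^0(Y)$, there are line bundles $L_i$ with
$L_i^{\otimes3}\cong\Oo_Y(C_i)$. Let $s_i$ be a section of $L_i^{\otimes 3}$ with divisor $C_i$, and let
$$X_0:=\{w_i^3=s_i\text{ for all }i\}\subset L_0\oplus\dots\oplus L_n.$$
This variety is finite over $Y$, hence projective. The $L_i$ become trivial on $\BB$, so the $s_i$ become functions with divisors $D_i$, and
$$\wh X:=X_0\times_Y\BB\cong Z_\BB.$$
In particular $X_0$ is smooth. The manifold $\wh X$ is connected, since the monodromies $t_i$ around the $D_i$ generate $G$.
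The group $\Gamma$ acts freely on $\wh X$, commuting with $G$, with quotient $X_0$.

Let $\Gamma_0=\Gamma$ and $\Gamma_m=\Gamma\cap\Gamma(N^{m+1})$. This is a decreasing sequence of normal subgroups of finite index
with trivial intersection. We obtain smooth connected projective varieties and unramified coverings
$$X_m:=\Gamma_m\backslash\wh X,\qquad q_m:\wh X\lra X_m.$$
By Lemma \ref{disjoint}, Lemma \ref{local} applies to $W=V$. We denote again by $\sigma\in H_n(\wh X)$ the resulting spherical class.
\end{nada}

\subsection*{Square integrable forms}
We use the following theorem of H\"ormander and Bombieri (Theorem 4.4.4 of \cite{Ho}). If $\varphi$ is
plurisubharmonic on a bounded pseudoconvex open set of $\CC^n$ and $e^{-\varphi}$ is integrable near a point $z^0$, then
there is a holomorphic function $f$ with $f(z^0)=1$ such that $|f|^2e^{-\varphi}$ is Lebesgue integrable on the whole set.

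\begin{lem}\label{period}
There is a square integrable holomorphic $n$-form on $\wh X$ with non-zero period on $\eps\sigma$.
\end{lem}
\begin{proof}
The $L^2$ norm of a form of type $(n,0)$ does not depend on the hermitian metric. For $\omega_f$, its square is a constant
multiple of the Lebesgue integral of $|f|^2e^{-\varphi}$ over $\BB$, where
$$\varphi=\sum_i\tfrac{2a_i}{3}\log|s_i|.$$
This function is plurisubharmonic, and smooth away from the $D_i$. Hence $\omega_f$ is square integrable for some $f\neq0$.
As $\BB$ is bounded, so is $\omega_{Qf}$ for every polynomial $Q\in\CC[z_1,\dots,z_n]$.

The function $F=f\prod c_i^{-a_i}$ is holomorphic and non-zero on $V$. It does not vanish identically on $\Delta$,
which has non-empty interior in $\RR^n$. By \ref{forms} and Lemma \ref{local}.(1), the period of $\omega_{Qf}$ on
$\eps\sigma$ is a non-zero constant times $\int_\Delta QF\,d\nu$, where $d\nu=\prod\ell_i^{-a_i/3}dz$ is a finite positive measure.
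By the Weierstrass theorem we can take $Q$ uniformly close to $\overline F$ on $\Delta$. The integral is then close to
$\int_\Delta|F|^2d\nu>0$.
\end{proof}

Let $\phi$ be a morphism of finitely generated free $\ZZ[\Gamma]$-modules. Write $\rk_m\phi$ for the rank over $\QQ$ of
$\QQ[\Gamma/\Gamma_m]\otimes_{\ZZ[\Gamma]}\phi$, and $\rk^{(2)}\phi$ for the von Neumann dimension of the closure
of the image of $\ell^2(\Gamma)\otimes_{\ZZ[\Gamma]}\phi$. The next theorem holds for every decreasing sequence of normal
subgroups of finite index with trivial intersection.

\begin{teo}[\cite{Lu}]\label{luck}
The quotient $\rk_m\phi/[\Gamma:\Gamma_m]$ converges to $\rk^{(2)}\phi$ as $m\to\infty$.
\end{teo}

\begin{prop}\label{survive}
Let $J_m\subset H_n(X_m)$ be the span of the classes $q_{m*}(\eps\gamma\sigma)$, for $\gamma\in\Gamma$.
Then $\dim J_m/[\Gamma:\Gamma_m]$ converges to a positive number. In particular $\dim J_m\to\infty$.
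\end{prop}
\begin{proof}
Lift to $\wh X$ a smooth triangulation and a hermitian metric of $X_0$. The simplicial chain groups
$K_j$ of $\wh X$ are finitely generated free $\ZZ[\Gamma]$-modules. Let $\theta\in K_n$ be a cycle representing a
non-zero multiple of $\eps\sigma$. Extend the boundary map $\partial:K_{n+1}\to K_n$ to
$$\partial':K_{n+1}\oplus\ZZ[\Gamma]\lra K_n$$
by sending the new generator to $\theta$. Then $\dim J_m=\rk_m\partial'-\rk_m\partial$. By Theorem \ref{luck}, it suffices
to show that $\rk^{(2)}\partial'>\rk^{(2)}\partial$. Since the von Neumann dimension is faithful, this amounts to showing
that $\theta$ is not in the closure of the space of boundaries in $\ell^2(\Gamma)\otimes_{\ZZ[\Gamma]}K_n$.

Let $\omega$ be the form of Lemma \ref{period}. By the mean value inequality for holomorphic functions and the compactness
of $X_0$, the integral of $\omega$ over an $n$-simplex is bounded by a uniform constant times the $L^2$ norm of $\omega$ on the
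neighbourhood of radius one of that simplex. These neighbourhoods have bounded overlap. Hence the integrals are
square summable, and integration of $\omega$ is a continuous functional on $\ell^2$-chains.
It vanishes on boundaries because $\omega$ is closed, and it does not vanish on $\theta$.
\end{proof}

\subsection*{The Hurewicz image}
For a closed oriented manifold $X$ of real dimension $2n$, the \textit{radical} of $\Pi_n(X)$ is
$\Pi_n(X)\cap\Pi_n(X)^\perp$, where the orthogonal is taken for the intersection form.

\begin{teo}\label{main}
For all $n\geq 2$ and $r\geq 1$ there exists a smooth connected complex projective variety $X$ of dimension $n$,
finite over a compact ball quotient, such that:
\begin{enumerate}[(1)]
\item The radical of $\Pi_n(X)$ has dimension at least $r$.
\item The image $\Pi_n(X)$ of the rational Hurewicz map is not a Hodge substructure of $H_n(X;\QQ)$.
\end{enumerate}
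\end{teo}
\begin{proof}
By Proposition \ref{survive} we can take $X=X_m$ with $\dim J_m\geq r$. The classes $\eps\gamma\sigma$ are linear
combinations of translates of $\sigma$, so they are spherical. Since $n\geq2$, every map $S^n\to X$ lifts to $\wh X$. Therefore
$$J_m\subset\Pi_n(X)\subset q_{m*}H_n(\wh X).$$
By Theorem \ref{isotropy} and (\ref{projection}), $J_m$ is orthogonal to $q_{m*}H_n(\wh X)$. Hence it lies in the radical, which proves (1).

Let $h\in H^2(X)$ be the pull-back of an ample class of $Y$. It is ample because $X\to Y$ is finite. Moreover
$q_m^*h=0$, because $\wh X\to Y$ factors through $\BB$. Thus $h\cap u=0$ for all $u\in\Pi_n(X)$, and Poincar\'e duality
takes $\Pi_n(X)$ into the primitive part of $H^n(X)$. By the Hodge-Riemann relations, the cup product is
non-degenerate on every Hodge substructure of the primitive part. Hence (1) implies (2).
\end{proof}

\section{An Application: The Cohomology of K\"ahler Groups}
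For a compact connected K\"ahler manifold $X$, denote by $I^k(X)$ the image of the natural map
$H^k(\pi_1(X);\QQ)\to H^k(X;\QQ)$. For $k\leq1$ this map is an isomorphism. We deduce from the case $n=2$ of
Theorem \ref{main} that these are the only degrees in which $I^k(X)$ is always a Hodge substructure.

\begin{teo}\label{groups}
There exists a smooth complex projective surface $X$ with the following property. For every compact K\"ahler surface $X'$
homotopy equivalent to $X$, the subspace $H^2(\pi_1(X');\QQ)$ of $H^2(X';\QQ)$ is not a Hodge substructure.
\end{teo}
\begin{proof}
Take $X$ as in Theorem \ref{main}, with $n=r=2$. Hopf's exact sequence
$$\pi_2(X')\lra H_2(X';\ZZ)\lra H_2(\pi_1(X');\ZZ)\lra 0$$
identifies $H^2(\pi_1(X');\QQ)$ with $I^2(X')$, and the latter with the annihilator of $\Pi_2(X')$.
Hence $J=I^2(X')\cap I^2(X')^\perp$ is Poincar\'e dual to the radical of $\Pi_2(X')$. A homotopy equivalence preserves
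spherical classes and, up to sign, the intersection form. So $\dim J\geq 2$.

If $I^2(X')$ were a Hodge substructure, then $J$ would be a totally isotropic one. A non-zero holomorphic
$2$-form $\omega$ has $\int\omega\wedge\bar\omega>0$, so $J$ would be of type $(1,1)$. By the Hodge index theorem, a totally
isotropic subspace of $H^{1,1}(X';\RR)$ has dimension at most one. This is a contradiction.
\end{proof}

\begin{cor}
For every $k\geq 2$ there is a smooth complex projective variety $X$ such that $I^k(X)$ is not a Hodge substructure of
$H^k(X;\QQ)$. Consequently $H^k(\pi_1(X);\QQ)$ has no mixed Hodge structure for which
$H^k(\pi_1(X);\QQ)\to H^k(X;\QQ)$ is a morphism.
\end{cor}
\begin{proof}
Let $X=S\times A$, where $S$ is the surface of Theorem \ref{groups} and $A$ is an abelian variety with $H^{k-2}(A)\neq 0$.
As $A$ is aspherical, the K\"unneth formula gives
$$I^k(X)=\bigoplus_j I^j(S)\otimes H^{k-j}(A).$$
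Suppose that this is a Hodge substructure. Then so is its K\"unneth component $I^2(S)\otimes H^{k-2}(A)$.
Let $\rho$ denote the action of the circle defining the Hodge structure of $H^2(S;\RR)$. For all $t$ we obtain
$$\rho(t)I^2(S)_\RR\otimes H^{k-2}(A;\RR)=I^2(S)_\RR\otimes H^{k-2}(A;\RR).$$
Hence $I^2(S)_\RR$ is stable under $\rho$, contrary to Theorem \ref{groups}. The last assertion holds because the image
of a morphism of mixed Hodge structures is a substructure.
\end{proof}

\end{document}
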